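# Gromov's total mean curvature conjecture under optimal integral hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the total mean curvature of the boundary $M^n$ of any compact Riemannian manifold in terms of the boundary metric, a lower bound for the scalar curvature, and the $L^{2n/(n+1)}$ norm of the negative part of the mean curvature. There is no spin assumption and no upper bound on the dimension. The exponent $2n/(n+1)$ is optimal. We also replace the scalar curvature bound by an integral one, for the optimal range of exponents.

## 1. Introduction

Let $(M^n,\gamma)$ be a closed Riemannian manifold, possibly disconnected, with $n\ge2$ and volume $|M|$. A *fill-in* is a compact Riemannian manifold $(X,g)$ with boundary $(M,\gamma)$. We write $R$ for its scalar curvature and $H$ for the mean curvature of its boundary, with $H=n$ for the unit ball. We put $x_-=\max(-x,0)$.

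Gromov [G2, p. 232] conjectured that $\int_MH$ is bounded above in terms of $(M,\gamma)$ and a lower bound for $R$. After earlier work on special boundaries, notably [ST, SWW], the best known results are the following.

* **Spin fill-ins.** If $X$ is spin, $R\ge-\lambda^2$ and $H\ge-\eta$, Bär [B1] proved that
$$\frac1{|M|}\int_MH\le C(M)+\sqrt{\tfrac n{n+1}}\,\lambda+\eta .$$
Frenck, Hanke and Hirsch [FHH] independently obtained a bound under the same hypotheses. Raulot [R] proved versions for spin initial data sets.
* **General fill-ins.** A bound is known when $H\ge0$, by [FHH] and Wang–Wei [WW]. In high dimensions this uses the hyperbolic positive mass theorem [HKLZ].
* **Counterexamples.** With no hypothesis on $H_-$, the conjecture is false for every $n\ge2$ (Bär [B2]; see also [W]).

Two questions remain. Does the bound hold for non-spin fill-ins when $H$ takes negative values? And how much control of $H_-$ is really needed? We answer both. Put
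$$p=\frac{2n}{n+1}.$$

**Theorem 1.** There is a constant $C_M$, depending only on $(M,\gamma)$, with the following property. Let $X$ be any fill-in, let $\lambda,\eta\ge0$, and put $\Lambda_0=\max\{\eta,\sqrt{n/(n+1)}\,\lambda\}$.

(a) If $R\ge-\lambda^2$, then
$$\frac1{|M|}\int_MH\le C_M+\Lambda_0+c_n\Big(\frac1{|M|}\int_M(H+\eta)_-^{p}\Big)^{1/p}.$$

(b) For every $q>p$, with no pointwise hypothesis,
$$\frac1{|M|}\int_MH\le C_M+\Lambda_0+c_{n,q}\Big(\frac1{|M|}\int_M(H+\eta)_-^{q}+\frac1{|M|}\int_X(R+\lambda^2)_-^{\frac{q+1}2}\Big)^{1/q}.$$

The constants $c_n$ and $c_{n,q}$ depend only on their subscripts.

**Theorem 2.** The exponents are optimal for every $n\ge2$.

(a) Let $1\le q<p$, and let $M$ be the disjoint union of two unit spheres. There are connected scalar-flat fill-ins with $\int_MH_-^q\to0$ and $\int_MH\to\infty$.

(b) Let $1<s\le\frac{p+1}2$, and let $M$ be the unit sphere. There are fill-ins with $H>0$, $\int_XR_-^s\to0$ and $\int_MH\to\infty$.

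When $H\ge-\eta$, Theorem 1(a) removes the spin assumption from Bär's theorem and replaces his sum by a maximum. The coefficient of $\lambda$ is optimal by [B1, Example 2]. To my knowledge, the integral estimates are new even for spin fill-ins and even for $n=2$. No Sobolev constant, volume or other interior quantity of $X$ enters the constants. For $n=2$ we have $p=4/3$, the exponent that occurs in the Bray–Jauregui mass of a zero area singularity [BJ].

**Method.** We work with initial data sets carrying an additional vector field, and prove an inequality between their boundary null expansions (Theorem 3). Its proof uses almost null collars, in which the energy condition reduces to a linear ordinary differential inequality. These collars replace the quasi-spherical flow and need no sign for $H$. A semilinear boundary value problem then turns any fill-in into such a data set. Its flux identity produces the exponent $p$.

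Handle attachments and boosts were first applied to this problem in [FHH], using the creases of Kazaras–Khuri–Lin. Our vector field generalizes the weight in Perelman's scalar curvature. Section 3 adapts the Jang equation argument of Schoen–Yau [SY2]. As in [BW], we keep the regularizing term instead of passing to a singular limit.

**Results used.** Besides standard elliptic theory, the existence of smooth $\mu$-bubbles in dimensions at most $7$ [G2, CL], and standard Dirac operator facts for $n=2$, we use two theorems.

**(T1)** [SY1] A closed oriented manifold of dimension $n\le7$ with a map of nonzero degree to $T^n$ has no metric of positive scalar curvature.

**(T2)** [G1, §2] Let $Y^m$ be compact and oriented, with $\partial Y=\partial_-\sqcup\partial_+$. Suppose that some map $Y\to T^{m-1}$ has nonzero degree on $\partial_-$. If $R\ge Q>0$, then $\operatorname{dist}(\partial_-,\partial_+)\le2\pi/\sqrt Q$.

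In high dimensions, (T2) rests on [SY3, Theorem 4.6]; see [BZ] for another approach to singular dimension descent. We need (T2) only when $n\ge7$, and any constant depending on $m$ would do in place of $2\pi$.

## 2. Weighted initial data

*Data* on a manifold $Y^{n+1}$ consist of a metric $g$, a symmetric 2-tensor $k$ and a vector field $Z$, all smooth. Put $J=\operatorname{div}k-d\operatorname{tr}k$ and
$$\beta=\frac{2(n-1)}{n+1},\qquad \beta'=\beta-\frac{n-1}n=\frac{(n-1)^2}{n(n+1)}<1,\qquad n'=\frac{n+1}n .$$
For a tangent vector $v$ define
$$G(v)=R+(\operatorname{tr}k)^2-|k|^2+2J(v)+2k(Z,v)-2\operatorname{div}Z,$$
$$\mathcal E(v)=G(v)-\beta|Z|^2+\beta'\langle Z,v\rangle^2 .$$
The data are *positive* if $\mathcal E(v)>0$ whenever $|v|\le1$. For $Z=0$ this is the strict dominant energy condition.

Let $\Sigma$ be a hypersurface with unit normal $\nu$ and second fundamental form $\mathrm{II}$. A superscript $\top$ denotes the tangential part, and we identify vectors with 1-forms. Put
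$$z=\langle Z,\nu\rangle,\qquad P=\operatorname{tr}_\Sigma k,\qquad\omega=k(\nu,\cdot)^\top,\qquad\theta_\pm=H+z\pm P .$$
On a boundary, $\nu$ is the outward normal unless stated otherwise.

**Theorem 3.** Let $n\ge3$. There is a constant $C_0=C_0(M,\gamma)>0$ with the following property. Suppose that a fill-in has positive data with $\omega=0$ and $\theta_+\ge A$ on $M$, where $A>0$ is a constant. Then
$$A\int_M\theta_-\le C_0|M| .$$

No lower bound on $\theta_-$ is assumed. The proof occupies the rest of this section and Sections 3 and 4.

### 2.1 A variation identity

**Lemma 4.** Let $\Sigma$ be a leaf of a local foliation by hypersurfaces with lapse $N>0$, in any dimension. Put
$$\Theta=\theta_+,\qquad\chi=\mathrm{II}+k^\top,\qquad U=\nabla^\Sigma\log N-\omega,\qquad W=U+Z^\top .$$
Then
$$R_\Sigma-2\operatorname{div}_\Sigma W=G(\nu)+2|U|^2+2\langle U,Z^\top\rangle+|\chi|^2-z^2+\Theta^2-2\Theta\operatorname{tr}k+2\nu(\Theta).\tag{1}$$

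*Proof.* Let $\xi=\nabla^\Sigma\log N=-\nabla_\nu\nu$. The Jacobi and Gauss equations give the first formula below. Splitting $\operatorname{div}k$ and $\operatorname{div}Z$ into normal and tangential parts gives the other two.
$$\begin{aligned}2\nu(H)&=R_\Sigma-R-H^2-|\mathrm{II}|^2-2\operatorname{div}_\Sigma\xi-2|\xi|^2,\\ \nu(P)&=-J(\nu)+\operatorname{div}_\Sigma\omega+2\langle\omega,\xi\rangle-\langle k^\top,\mathrm{II}\rangle+Hk(\nu,\nu),\\ \nu(z)&=\operatorname{div}Z-\operatorname{div}_\Sigma Z^\top-Hz-\langle Z,\xi\rangle.\end{aligned}$$
Substitute these into the right side of (1) and expand, using $\operatorname{tr}k=P+k(\nu,\nu)$ and $k(Z,\nu)=zk(\nu,\nu)+\langle\omega,Z^\top\rangle$. ∎

### 2.2 Gluing with a boost

**Lemma 5.** Let $Y^1,Y^2$ be compact manifolds with positive data, glued isometrically along a union $\Sigma$ of boundary components. Let $\nu$ point from $Y^1$ to $Y^2$. Suppose that $\omega^1=\omega^2=0$ and $\theta^2_\pm\le e^{\pm\ell}\theta^1_\pm$ on $\Sigma$, for a constant $\ell$. Then the union has positive data that agree with the given data outside any prescribed neighbourhood of $\Sigma$.

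*Proof.* Write $g^i=dt^2+\gamma^i_t$ in normal coordinates with $\partial_t=\nu$, and extend both data smoothly across $t=0$. Then $\gamma^2_t-\gamma^1_t=t\Gamma_t$ with $\Gamma$ smooth.

Choose a smooth nondecreasing function $\zeta(r)$ with $\zeta=0$ for $r\le-1$ and $\zeta(r)+\zeta(-r)=1$. Its primitive $b(r)=\int_{-1}^r\zeta$ equals $r$ for $r\ge1$. With $r=t/\delta$, put
$$g=dt^2+\gamma_t,\qquad\gamma_t=\gamma^1_t+\delta b(r)\Gamma_t,$$
$$k=(1-\zeta)k^1+\zeta k^2+\frac{\ell\zeta'(r)}\delta\,dt^2+\frac{f_1(x,r)}n\gamma_t,\qquad Z=(1-\zeta)Z^1+\zeta Z^2+f_2(x,r)\partial_t .$$
In the layer $|r|\le1$, the expansions $\theta_\pm$ of the level sets are smooth functions of $(x,r,\delta)$. At $\delta=0$ they equal $(1-\zeta)\theta^1_\pm+\zeta\theta^2_\pm+f_2\pm f_1$. Define $f_1,f_2$ by requiring these values to be
$$\bar\theta_\pm=e^{\pm\ell\zeta}\big((1-\zeta)\theta^1_\pm+\zeta e^{\mp\ell}\theta^2_\pm\big).$$
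Then $f_1=f_2=0$ for $|r|\ge1$, so the data are unchanged outside the layer. The hypothesis gives
$$D_\pm:=\partial_r\bar\theta_\pm\mp\ell\zeta'\bar\theta_\pm\le0 .$$

Put $\varpi=\ell\zeta'/\delta$ and $s=\langle v,\partial_t\rangle$. In the layer, up to errors that are bounded as $\delta\to0$,
$$R=-2\partial_tH,\qquad(\operatorname{tr}k)^2-|k|^2=2\varpi P,\qquad J(v)=s(\varpi H-\partial_tP),$$
$$k(Z,v)=s\varpi z,\qquad\operatorname{div}Z=\partial_tz .$$
The tangential part of $J$ is bounded because $\omega^i=O(t)$ and $\varpi$ depends only on $t$. Hence, in the layer,
$$\mathcal E(v)=-\delta^{-1}\big((1+s)D_++(1-s)D_-\big)+O(1)\ge-C .$$

Now replace $Z$ by $Z-f(t)\partial_t$, where $0\le f\le1$. After enlarging $C$, this changes $\mathcal E$ by at least $2f'-Cf/\delta$ in the layer, and by at least $2f'-Cf$ outside it. In the layer take $f=\delta e^{K(1+t/\delta)}$ with $K>C$. This makes $\mathcal E$ positive there.

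Extend $f$ smoothly, with support in a fixed small interval, so that $0\le f\le C_K\delta$ and $f'\ge-C_K\delta$. Outside the layer, $\mathcal E$ had a positive lower bound independent of $\delta$. So it stays positive for small $\delta$. ∎

### 2.3 Almost null collars

Let $\Sigma$ be a union of boundary components of a compact manifold with positive data, and let $w\in C^\infty(\Sigma)$. We say that $\Sigma$ *carries* $(\gamma,w)$ if its metric is $\gamma$, if $\omega=0$ on $\Sigma$, and if there is a constant $A>0$ with
$$\theta_+\ge A,\qquad A\theta_-\ge w .$$
Lemma 5, with $e^\ell=L/A$, gives the following rule.

> **(∗)** If $\Sigma$ carries $(\gamma,w)$, we may attach any positive data whose incoming boundary has metric $\gamma$, $\omega=0$, $\theta_+=L$ and $L\theta_-\le w$, for a constant $L>0$. Here the normal points into the new piece.

**Lemma 6.** There is a constant $\kappa_n\ge3$ with the following property. Let $\gamma_t$, $t\in[t_0,t_1]$, be a smooth path of metrics on $\Sigma$, and let $a(x,t)>0$ be smooth. Put $B=\partial_t\gamma_t/(2a)$, and let $\kappa\ge\kappa_n(1+\max|B|^2)$ be a constant. Using the metric $\gamma_t$, put
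$$\xi=\nabla\log a,\qquad j=\operatorname{div}B+B(\xi,\cdot)-(\kappa-\tfrac12)\xi .$$
Suppose that a smooth function $w(x,t)$ satisfies
$$\partial_tw+\kappa aw<\frac a2\big(R_{\gamma_t}-4|j|^2\big)-\Delta_{\gamma_t}a .\tag{2}$$
If $\Sigma$ carries $(\gamma_{t_0},w(t_0))$, then for all large $L$ we can attach a collar with positive data whose outer boundary has metric $\gamma_{t_1}$ and
$$\omega=0,\qquad\theta_+=L,\qquad\theta_-=w(t_1)/L .$$
In particular, the new boundary carries $(\gamma_{t_1},w(t_1))$.

*Proof.* Take $g=(a/L)^2dt^2+\gamma_t$. Then $\nu=(L/a)\partial_t$ and $\mathrm{II}=LB$. Let $B^\circ$ be the trace-free part of $B$. Define $Z=z\nu$ and $k$ by
$$z=\tfrac12(L+w/L)-L\operatorname{tr}B,\qquad k^\top=LB^\circ+\frac{L-w/L}{2n}\gamma_t,\qquad\omega=0,\qquad\operatorname{tr}k=\kappa L+\frac zn .$$
On every leaf, $\theta_+=L$ and $\theta_-=w/L$. Applying (1) to $k$ and to $-k$ gives
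$$\mathcal E(\pm\nu)=R_{\gamma_t}-\frac{2\Delta a}a-|(\mathrm{II}\pm k^\top)^\circ|^2-2\nu(\theta_\pm)+\theta_\pm\Big(\pm2\operatorname{tr}k-n'\theta_\pm+\frac{2z}n\Big).$$
Therefore, as $L\to\infty$,
$$E_-:=\mathcal E(-\nu)=R_{\gamma_t}-\frac{2\Delta a}a-\frac{2\partial_tw}a-2\kappa w+O(L^{-2}),$$
$$E_+:=\mathcal E(\nu)-4z^2=L^2\big(2\kappa-n'-4|B^\circ|^2\big)+\frac{4Lz}n-4z^2+O(1).$$
For a suitable $\kappa_n$ and large $L$ we have $E_+\ge L^2$. By (2), we also have $E_-\ge4|j|^2+\epsilon$ for large $L$, with $\epsilon>0$ independent of $L$.

Since $\omega=0$, the tangential part of $J$ is
$$J^\top=\operatorname{div}_\Sigma k^\top-d_\Sigma\operatorname{tr}k+k^\top(\xi,\cdot)-k(\nu,\nu)\xi=Lj+O(L^{-1}).$$
So $E_+E_->4|J^\top|^2$ for large $L$.

Let $|v|\le1$ and $s=\langle v,\nu\rangle$. Using $1-s^2\le2(1+s)$, we find
$$\begin{aligned}\mathcal E(v)&=\tfrac{1+s}2\mathcal E(\nu)+\tfrac{1-s}2\mathcal E(-\nu)-\beta'(1-s^2)z^2+2J(v^\top)\\&\ge\tfrac{1+s}2E_++\tfrac{1-s}2E_--2|J^\top|\sqrt{1-s^2}>0 .\end{aligned}$$
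The last step is the inequality of arithmetic and geometric means. Now apply (∗). ∎

## 3. An obstruction

Throughout this section $n\ge3$. A *band* is a compact connected oriented manifold $Y^{n+1}$ with $\partial Y=T\sqcup S$, where $T$ is connected, together with a map $Y\to T^n$ of nonzero degree on $T$. The set $S$ is then nonempty.

**Lemma 7.** Let $c=\frac9{10}$ if $n\le6$, and $c=\frac{21}{20}$ if $n\ge7$. Suppose that a Riemannian band has a vector field $W$ with
$$R-2\operatorname{div}W-c|W|^2\ge Q$$
for a constant $Q>0$. Then $\operatorname{dist}(T,S)$ is bounded in terms of $n$ and $Q$.

*Proof.* For $\varphi$ vanishing on the boundary, integration by parts gives
$$\int\tfrac4c|\nabla\varphi|^2+R\varphi^2\ge Q\int\varphi^2 .$$
Let $\psi$ be the positive first Dirichlet eigenfunction of $-\frac4c\Delta+R$, and put $F=\frac2c\log\psi$. After removing arbitrarily thin boundary collars, $F$ is smooth and
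$$R-2\Delta F-c|\nabla F|^2\ge Q .$$

If $n\ge7$, the left side is the scalar curvature of $g+e^{F/10}g_{\rm flat}$ on $Y\times T^{20}$. The claim then follows from (T2).

Let $n\le6$, and suppose that $D=\operatorname{dist}(T,S)>6\pi/\sqrt Q$. Choose a smooth function $\rho:Y\to[0,D]$ with $|\nabla\rho|\le2$, $\rho^{-1}(0)=T$ and $\rho^{-1}(D)=S$. The function $\mu=\sqrt Q\cot(\pi\rho/D)$ satisfies
$$2|\nabla\mu|<\tfrac34(Q+\mu^2).$$
A minimizing $\mu$-bubble, with area and volume weighted by $e^F$, has a smooth closed boundary $\Sigma$ in the interior that is homologous to $T$.

Use the data $k=0$, $Z=\nabla F$. Then $\Theta=H+z=\mu$ on $\Sigma$. Moving $\Sigma$ by a positive first eigenfunction of the stability operator on each component gives a foliation with $\nu(\Theta-\mu)\ge0$ along $\Sigma$. Write $W_\Sigma=U+Z^\top$. Since $|\mathrm{II}|^2\ge(\mu-z)^2/6$, identity (1) gives
$$\begin{aligned}R_\Sigma-2\operatorname{div}W_\Sigma\ge{}&\Big[2|U|^2+2\langle U,Z^\top\rangle+\tfrac9{10}|Z^\top|^2\Big]\\&+\Big[\mu^2+\tfrac16(\mu-z)^2-\tfrac1{10}z^2\Big]+Q-2|\nabla\mu| .\end{aligned}$$
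The first bracket is at least $\frac89|W_\Sigma|^2$, and the second is at least $\frac34\mu^2$. Hence the operator $-\frac92\Delta+R_\Sigma$ is positive. As $\frac92\le\frac{4(n-1)}{n-2}$, the conformal Laplacian of $\Sigma$ is positive too. Some component of $\Sigma$ maps to $T^n$ with nonzero degree, which contradicts (T1). ∎

**Proposition 8.** No band has positive data with $\theta_+,\theta_->0$ on $T$, and with $\theta_+>1$ and $\theta_->-1$ on $S$.

*Proof.* Suppose that such data exist. Put $b=0$ on $T$ and $b=1$ on $S$, so that
$$-\theta_-<b<\theta_+\quad\text{on }\partial Y.\tag{3}$$
For a function $f$ write $\tau=(1+|\nabla f|^2)^{-1/2}$ and $v=\tau\nabla f$. For $\sigma>0$ consider the problem
$$\mathcal J[f]:=\operatorname{div}v+\langle Z,v\rangle+\operatorname{tr}k-k(v,v)=\sigma f,\qquad f|_{\partial Y}=b/\sigma .\tag{4}$$

Extend $k$ and $Z$ trivially to $(Y\times\mathbb R,g+dy^2)$. The vertical translates of the graph $\Sigma$ of $f$ form a foliation with normal $\nu=(v,-\tau)$ and lapse $\tau$. Equation (4) says that $\Theta=\sigma f$ on all leaves. In particular,
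$$\nu(\Theta)=\sigma\tau|\nabla f|^2\ge0 .$$

*Step 1: existence.* The maximum principle gives $|\sigma f|\le\max(1,\sup|\operatorname{tr}k|)$.

Let $d$ be the distance to $\partial Y$. As $K\to\infty$, the functions $\mathcal J[b/\sigma+Kd]$ and $\mathcal J[b/\sigma-Kd]$ converge uniformly near $\partial Y$ to the quantities $-\theta_-$ and $\theta_+$ of the level sets of $d$. By (3), the functions $b/\sigma\pm Kd$ are barriers on a fixed thin collar when $K$ is large. This bounds $|\nabla f|$ on $\partial Y$.

At an interior minimum of $\tau$ we have $\nabla_\nu\nu=0$, so $\nu(z+P)\le C$. There we also have
$$\nu(H)=-\Delta_\Sigma\tau/\tau-|\mathrm{II}|^2-\operatorname{Ric}(\nu,\nu)\le C .$$
Thus $\sigma\tau|\nabla f|^2\le2C$ at that point, and $|\nabla f|$ is bounded on $Y$. Higher estimates follow from quasilinear elliptic theory [GT, Chapters 6 and 13].

Choose a vector field $Z_0$ with $H+\langle Z_0,\nu\rangle>0$ on $\partial Y$. Deform $(k,Z,b)$ linearly to $(0,Z_0,0)$, where $f=0$ is a solution. Condition (3) and the estimates hold uniformly along this path. The linearization is invertible because $\sigma>0$. The continuity method therefore solves (4).

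*Step 2: curvature of the graph.* Where $v\ne0$, let $e=(\tau v/|v|,|v|)$. This is a unit tangent vector of $\Sigma$, and $\partial_y=|v|e-\tau\nu$. Differentiate $\tau=-\langle\nu,\partial_y\rangle$, and use $k(\partial_y,\cdot)=0$ and $\langle Z,\partial_y\rangle=0$. This gives
$$|v|\chi(e,e)=-\tau U_e,\qquad|v|Z_e=\tau z,$$
where the subscript denotes the $e$-component. Hence $z\chi(e,e)=-U_eZ_e$. Since $\operatorname{tr}\chi=\Theta-z$ and $e^\perp\subset T\Sigma$ has dimension $n$,
$$|\chi|^2\ge\tfrac1n\big(\Theta-z-\chi(e,e)\big)^2\ge\tfrac1n\big(z^2-2z\Theta-2U_eZ_e\big).$$
Where $v=0$ we have $z=0$, and we simply omit the term $U_eZ_e$.

We also have $G(\nu)=\mathcal E(v)+\beta|Z^\top|^2+\frac{n-1}nz^2$. So (1) yields
$$R_\Sigma-2\operatorname{div}_\Sigma W\ge\mathcal E(v)-C|\sigma f|+\Big[2|U|^2+2\langle U,Z^\top\rangle+\beta|Z^\top|^2-\tfrac2nU_eZ_e\Big],$$
where $C$ is independent of $\sigma$.

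The bracket is at least $c|W|^2$, with $c$ as in Lemma 7. Working component by component, it suffices to check that
$$(2-c)(\beta-c)\ge(\rho-c)^2\quad\text{for }\rho\in\{1,1-\tfrac1n\}.$$
For $c=\frac9{10}$ and $n\ge3$ we have $\beta\ge1$. The left side is then at least $0.11$, and the right side is at most $(7/30)^2<0.06$. For $c=\frac{21}{20}$ and $n\ge7$ we have $\beta\ge\frac32$. The left side then exceeds $0.4$, and the right side is less than $0.04$.

*Step 3: a long band.* By Step 2 there are $Q>0$ and $\epsilon_0\in(0,1)$, independent of $\sigma$, such that
$$R_\Sigma-2\operatorname{div}_\Sigma W-c|W|^2\ge Q\quad\text{wherever }|\sigma f|\le\epsilon_0 .$$
Choose $\epsilon\in(\epsilon_0/2,\epsilon_0)$ so that $\pm\epsilon$ are regular values of $\sigma f$. The component of $\{|\sigma f|\le\epsilon\}\subset\Sigma$ containing $T$ is disjoint from $S$, and it is a band. Its width is at least $\epsilon/\sigma$, because $|\nabla^\Sigma f|\le1$. For small $\sigma$ this contradicts Lemma 7. ∎

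## 4. Proof of Theorem 3

Passing to orientation double covers, we may assume that the fill-in is oriented. The boundary of the cover is the orientation cover of $M$, which depends only on $M$. Put $w=A\theta_-$, so that $M$ carries $(\gamma,w)$.

Choose finitely many smooth functions $\varrho_i\ge0$ with no common zero, each compactly supported in a small coordinate ball. Put
$$\psi_i=\Big(\frac{\varrho_i}{1+\varrho_i}\Big)^{\kappa_n},\qquad\phi=\Big(\sum_i\psi_i\Big)^{-1}.$$
It suffices to bound each integral $\int_M\phi\psi_iw$ from above. Fix $i$, drop the index, and call the coordinate ball $D$. The constants $C_1,C_2,C_3,P_0,\kappa'$ below depend only on $(M,\gamma)$ and on choices that are independent of the fill-in and its data.

**Step 1: localization.** Apply Lemma 6 on $[\epsilon,1]$ with
$$\gamma_t=\gamma,\qquad\kappa=\kappa_n,\qquad a=\frac1{t+\varrho}.$$
Let $w(t)$ solve
$$\partial_tw+\kappa aw=f:=\frac a2(R_\gamma-4|j|^2-1)-\Delta a,\qquad w(\epsilon)=w .$$
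We have $|f|\le C(t+\varrho)^{-3}$, with $C$ independent of $\epsilon$ and $w$. Since $\kappa\ge3$,
$$\partial_t\big((t+\varrho)^\kappa w(t)\big)=(t+\varrho)^\kappa f\ge-C' .$$
Integrate, and take $\epsilon$ small depending on $w$. The new boundary then carries $(\gamma,\psi w-C_1)$.

**Step 2: transfer to a torus.** Let $T_0$ be $T^n$ with an open ball removed. Attach $T_0\times[0,1]$ to $M\times[-1,0]$ by gluing $\partial T_0\times[0,1]$ to a coordinate annulus in $M\times\{0\}$ that surrounds $\overline D$. Smooth the corners by adding material near the boundary of the annulus. The result is an oriented manifold $E$ with
$$\partial E=(M\times\{-1\})\sqcup T\sqcup S,\qquad T\cong T^n,\qquad D\times\{0\}\subset T .$$
Fix a metric on $E$ extending $\gamma+dt^2$. Let $H_E$ be the mean curvature of $T\sqcup S$. For $0<\delta<1$, let $E_\delta$ be $E$ with $M\times[-1,-\delta)$ removed.

Choose $\zeta\in C_c^\infty(D)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\operatorname{supp}\varrho$. For a large constant $P_0$, define data on $E_\delta$ by
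$$k=\frac1n\Big(P_0-\frac{\psi w}{2P_0}\Big)g,\qquad Z=\Big(\frac{\psi w}{2P_0}-\Big(1+\frac t\delta\Big)\zeta\Big)\partial_t .$$
Here $\psi w$ and $\zeta$ are extended by zero outside $D\times[-\delta,0]$.

Off $\operatorname{supp}\varrho\times[-\delta,0]$ we have $J=0$, $|Z|\le1$ and $\operatorname{div}Z\le0$. So there
$$\mathcal E\ge\min R_E+n'P_0^2-2P_0/n-2 .$$
Fix $P_0$ so large that this is positive, $P_0^2\ge C_1$, and $P_0/2\ge1+\max|H_E|$. On $\operatorname{supp}\varrho\times[-\delta,0]$ we have $\mathcal E=2/\delta+O(1)$. The data are therefore positive when $\delta$ is small, depending on $w$.

At $t=-\delta$, with normal $\partial_t$, we have $\theta_+=P_0$ and $P_0\theta_-=\psi w-P_0^2$. So we can attach $E_\delta$ by (∗). On $T\sqcup S$ we have $\omega=0$ and
$$\theta_+=H_E-\zeta+P_0\ge\frac{P_0}2,\qquad\theta_-=H_E-\zeta-P_0+\frac{\psi w}{P_0}.$$
Thus $T\sqcup S$ carries $(\gamma_E,\frac12\psi w-C_2)$, where the induced metric $\gamma_E$ is independent of $\delta$.

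Project $T_0\times[0,1]$ to $T_0/\partial T_0\cong T^n$, and send everything else to the base point. This map has degree $\pm1$ on $T$. So the component of the enlarged manifold that contains $T$ is a band.

**Step 3: flattening.** By Moser's theorem, every smooth positive density on $T$ is the volume density of a flat metric. Choose a flat metric $\gamma_\flat$ whose density is $\phi\,d\mathrm{vol}_\gamma$ on $\operatorname{supp}\varrho$.

Apply Lemma 6 to $T$, using the linear path from $\gamma_E$ to $\gamma_\flat$ on $[0,1]$, with $a=1$ and a large constant $\kappa'$. The right side of (2) is independent of the fill-in. Hence the new torus carries $(\gamma_\flat,w')$, where
$$w'=\tfrac12e^{-\kappa'}\psi w-C_3 .$$
It remains to show that $\int_Tw'\,d\mathrm{vol}_{\gamma_\flat}\le0$, since this bounds $\int_M\phi\psi w$.

**Step 4: averaging.** Suppose that the mean value $\bar w'$ of $w'$ is positive. We use Lemma 6 twice, with $\gamma_t=\gamma_\flat$ and $\kappa=\kappa_n$. Let $\epsilon>0$ be small.

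First take $a=1$, and solve $\partial_tw+\kappa w=-\epsilon^2$ for time $\kappa^{-1}\log(1/\epsilon)$, starting from $w'$. The new torus carries $(\gamma_\flat,\epsilon w'-\epsilon^2)$.

Next choose a smooth function $F$ on $T$ with
$$\kappa^{-1}(1-e^{-\kappa})\Delta F=e^{-\kappa}(w'-\bar w').$$
Take $a=1+\epsilon F$, so that $j=O(\epsilon)$. Solve
$$\partial_tw+\kappa aw=-\epsilon\Delta F-2a|j|^2-\epsilon^2$$
for time $1$, starting from $\epsilon w'-\epsilon^2$. The final value is $\epsilon e^{-\kappa}\bar w'+O(\epsilon^2)$, which is positive for small $\epsilon$. So we reach $\theta_+,\theta_->0$ on $T$.

Finally, attach to $S$ any collar from Lemma 6 with $L$ large. This gives $\theta_+>1$ and $\theta_->-1$ on $S$, contradicting Proposition 8. ∎

## 5. Proof of Theorem 1

As before, we may assume that $X$ is oriented. In case (a) put $q=p$. Let $\Lambda$ be any number strictly larger than the quantity multiplying $c_n$ or $c_{n,q}$ in the theorem. Let $A>0$, and put
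$$h_0=\Lambda_0+\Lambda+A,\qquad\alpha=\frac{n+1}{n-1}.$$

### 5.1 The data

For $\vartheta\in(0,1]$ and $u\ge1$, define
$$h(u)=h_0u^{\alpha/n}\cosh(\vartheta n'\log u),\qquad b=\frac\alpha n+\vartheta n',\qquad r=1+\frac1b,\qquad\epsilon=n'(1-\vartheta^2).$$
Then $h\ge h_0$ and $\frac12h_0u^b\le h\le h_0u^b$. Therefore
$$h^{r-1}\le h_0^{r-1}u\le(2h)^{r-1}.\tag{5}$$
In case (a) take $\vartheta=1$, which gives $b=\alpha$, $r=p$ and $\epsilon=0$. In case (b) fix $\vartheta<1$, depending only on $n$ and $q$, so that $r\le q$.

For a smooth function $u\ge1$ on $X$, consider the data
$$k=\frac{h(u)}ng,\qquad Z=\alpha\nabla\log u .$$
We have $J=-dh$, $\beta\alpha^2=2\alpha$ and $\beta'\alpha^2=n'$. Writing $y=\langle\nabla\log u,v\rangle$, we obtain
$$\mathcal E(v)=R-2\alpha\frac{\Delta u}u+n'(h^2+y^2)-2\Big(uh'(u)-\frac\alpha nh\Big)y .$$
The definition of $h$ gives $|uh'-\alpha h/n|\le\vartheta n'\sqrt{h^2-h_0^2}$. Minimizing over $y$, we find
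$$\mathcal E(v)\ge R-2\alpha\frac{\Delta u}u+n'h_0^2+\epsilon(h^2-h_0^2).\tag{6}$$

Choose smooth functions $V\ge(H+\eta+\Lambda)_-$ on $M$ and $Q\ge(R+\lambda^2+\Lambda^2)_-$ on $X$, with $Q=0$ in case (a), such that
$$\int_MV^m+\int_XQ^{(m+1)/2}\le|M|\Lambda^m\quad\text{for }m\in\{1,r\}.\tag{7}$$
This is possible by uniform approximation and the strict choice of $\Lambda$, because
$$(H+\eta+\Lambda)_-^m\le\Lambda^{m-q}(H+\eta)_-^q,\qquad(R+\lambda^2+\Lambda^2)_-^{\frac{m+1}2}\le\Lambda^{m-q}(R+\lambda^2)_-^{\frac{q+1}2}.$$

Write $d=h(u)-h_0$, and consider the problem
$$-2\alpha\Delta u=\big(Q-\epsilon(h^2-h_0^2)\big)u\ \text{ in }X,\qquad\alpha\,\partial_\nu u=(V-d)u\ \text{ on }M.\tag{8}$$
The constant $1$ is a subsolution, and every large constant is a supersolution. Monotone iteration gives a smooth solution $u\ge1$.

By (6), the resulting data satisfy $\mathcal E\ge n'h_0^2-\lambda^2-\Lambda^2>0$. On $M$ we have $\omega=0$ and
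$$\theta_+=H+V+h_0\ge A,\qquad\theta_-=H+V-h_0-2d\ge H-h_0-2d .\tag{9}$$

### 5.2 The flux estimate

In this subsection, constants depend only on $n$ and $q$. The divergence theorem applied to (8) gives
$$\int_Mud=\int_Mu(2V-d)+\int_Xu\big(Q-\epsilon(h^2-h_0^2)\big).$$
The first integrand on the right is positive only where $d<2V$. The second vanishes in case (a). In case (b) it is positive only where $d^2<Q/\epsilon$.

Put $\Psi(t)=(h_0+t)^{r-1}t$. Multiplying by $h_0^{r-1}$ and using (5) and (7), we get
$$\int_M\Psi(d)\le c\int_M\big(h_0^{r-1}V+V^r\big)+c\int_X\big(h_0^{r-1}Q+Q^{\frac{r+1}2}\big)\le c'|M|\Psi(\Lambda),$$
with $c'\ge1$. The function $\Psi$ is convex and increasing on $[0,\infty)$, and $c'\Psi(\Lambda)\le\Psi(c'\Lambda)$. Jensen's inequality gives
$$\frac1{|M|}\int_Md\le c'\Lambda.\tag{10}$$

### 5.3 Conclusion for $n\ge3$

Theorem 3, together with (9) and (10), gives
$$\frac1{|M|}\int_MH\le\frac{C_0}A+A+\Lambda_0+(1+2c')\Lambda .$$
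Take $A=\sqrt{C_0}$, and let $\Lambda$ decrease to its infimum. This proves Theorem 1 with $C_M=2\sqrt{C_0}$.

### 5.4 The case $n=2$

It suffices to prove the conclusion of Theorem 3 for the data of §5.1. An oriented 3-manifold is spin, so we can adapt Bär's argument.

Put $F=\frac\alpha n\log u$, $\tilde g=e^{2F}g$ and $\tilde h=e^{-F}h$. For a suitably directed unit vector $v$ parallel to $\nabla u$ (any unit vector where $\nabla u=0$), the conformal change formulas give
$$\tilde R+n'\tilde h^2-2|d\tilde h|_{\tilde g}=e^{-2F}\mathcal E(v)>0,\qquad\tilde H\pm\tilde h=e^{-F}\theta_\pm.\tag{11}$$
We work in the metric $\tilde g$. As in [B1, §2], let $P^\pm$ be the eigenprojections of Clifford multiplication by $-i\nu$. They project onto the half-spinor bundles of $M$, which the boundary Dirac operator $D_M$ interchanges.

Let $\mu=n'\tilde h/2>0$. For a spinor with $D\Phi=i\mu\Phi$, define a vector field $I$ by $\langle I,v\rangle=-\langle iv\cdot\Phi,\Phi\rangle$. Then
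$$|I|\le|\Phi|^2,\qquad\operatorname{div}I=2\mu|\Phi|^2,\qquad\langle I,\nu\rangle=|P^+\Phi|^2-|P^-\Phi|^2 .$$
Consequently, the elliptic problem $D\Phi=i\mu\Phi$, $P^+\Phi=\varphi$ has trivial kernel. The same argument applies to its adjoint. As in [B1, Proposition 1], the problem therefore has a smooth solution for every smooth half-spinor $\varphi$.

The integrated Lichnerowicz formula reads
$$\int_X|\nabla\Phi|^2+\tfrac14\tilde R|\Phi|^2-|D\Phi|^2=\int_M\langle D_M\Phi,\Phi\rangle-\tfrac12\tilde H|\Phi|^2 .$$
Add the divergence theorem for $\frac12\tilde hI$, and use $|\nabla\Phi|^2\ge|D\Phi|^2/(n+1)$. The interior integrand is then at least $\frac14(\tilde R+n'\tilde h^2-2|d\tilde h|)|\Phi|^2$, which is nonnegative by (11). Hence
$$\int_M(\tilde H-\tilde h)|\varphi|^2\le\int_M4\operatorname{Re}\langle D_M\varphi,P^-\Phi\rangle-(\tilde H+\tilde h)|P^-\Phi|^2\le\int_M\frac{4|D_M\varphi|^2}{\tilde H+\tilde h}.$$

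Replace $\varphi$ by $e^{-F/2}\varphi$ and use the conformal covariance of $D_M$. In the original metric $\gamma$, this becomes
$$\int_M\theta_-|\varphi|^2\le\int_M\frac{4|D_M\varphi|^2}{\theta_+}\le\frac4A\int_M|D_M\varphi|^2 .$$
Sum over a fixed finite family of half-spinors with $\sum_j|\varphi_j|^2=1$, obtained from a partition of unity. Since $M$ has finitely many orientations and spin structures, we get $A\int_M\theta_-\le C_0|M|$ with $C_0=C_0(M,\gamma)$. The argument of §5.3 now completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

**(a)** Let $X=\{1\le|x|\le\rho\}\subset\mathbb R^{n+1}$. For $|a|<1$ put
$$U_a=\Big(\frac{1-|a|^2}{|x-a|^2}\Big)^{\frac{n-1}2}.$$
This function is harmonic on $X$. Inversion about $a$ identifies $\{|x|\ge1\}$, with the metric $U_a^{4/(n-1)}dx^2$, with a punctured Euclidean unit ball.

Let $u_a$ be the harmonic function on $X$ equal to $U_a$ on $|x|=1$ and to $\rho^{-(n-1)/2}$ on $|x|=\rho$. The metric $u_a^{4/(n-1)}dx^2$ is scalar-flat, and both boundary components are unit spheres. As $|a|\to1$, we have, smoothly on $X$,
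$$u_a-U_a\to\rho^{-\frac{n-1}2}\,\frac{1-|x|^{1-n}}{1-\rho^{1-n}}.$$

The mean curvature of a metric $u^{4/(n-1)}dx^2$ is $u^{-\frac{n+1}{n-1}}\big(H_{\rm eucl}u+\frac{2n}{n-1}\partial_\nu u\big)$. On the outer sphere it follows that, uniformly,
$$H\to n+\frac{2n}{\rho^{n-1}-1}.$$
On the inner sphere it follows that $H\ge n-C_\rho U_a^{-(n+1)/(n-1)}$. So for $|a|$ near $1$,
$$\int_MH_-^q\le C_\rho^q\int_{S^n}U_a^{\frac{2n-q(n+1)}{n-1}}\,dA_{\rm eucl}.$$

For $q<p$ the exponent lies strictly between $0$ and $\frac{2n}{n-1}$. Also $U_a\to0$ in measure on $S^n$, while $\int_{S^n}U_a^{2n/(n-1)}=|S^n|$. Hence the right side tends to $0$, and so does $\int_MH_-$. Now let $\rho\to1$, choosing $|a|$ sufficiently close to $1$ for each $\rho$.

**(b)** Let $K>0$ and $\epsilon,\delta\in(0,1)$. On the ball $r\le1$ take the smooth metric
$$g=\frac{dr^2}{1+\mu r^{1-n}}+r^2g_{S^n},\qquad\mu(r)=Kr^{n+1}(r^2+\delta^2)^{\frac{\epsilon-n-1}2}.$$
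Its boundary is the unit sphere, with $H=n\sqrt{1+\mu(1)}$. Moreover,
$$R=-\frac{n\mu'}{r^n},\qquad\mu\le Kr^\epsilon,\qquad\frac{r\mu'}\mu=\epsilon+\frac{(n+1-\epsilon)\delta^2}{r^2+\delta^2}.$$
The volume element is at most $\mu^{-1/2}r^{(3n-1)/2}\,dr\,dA_{S^n}$. Since $(n+1)s\le(3n+1)/2$,
$$\int_XR_-^s\le CK^{s-\frac12}\int_0^1\Big(\frac{r\mu'}\mu\Big)^sr^{\epsilon(s-\frac12)}\frac{dr}r .$$
As $\delta\to0$, the right side tends to $C'K^{s-1/2}\epsilon^{s-1}$ by dominated convergence, while $H\to n\sqrt{1+K}$. Choose $K$ large, then $\epsilon$ small, and then $\delta$ small. ∎
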